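\documentclass[11pt,reqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\F{\mathcal F}\def\H{\mathcal H}\def\P{\mathcal P}
\def\U{\mathcal U}\def\Z{\mathcal Z}
\def\e{\mathbf e}\def\f{\mathsf f}\def\sS{\mathsf S}
\def\sl{\mathfrak{sl}}\def\del{\partial}

\begin{document}

\title[The Fateev model and periods of hypergeometric opers]{Local integrals of motion of the Fateev model\\ and periods of hypergeometric opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the eigenvalue formula of the ODE/IM correspondence for the local integrals of motion of the conformal Fateev model, in every spin and at every level, for generic parameters. The vacuum eigenvalues are the WKB periods of a perturbed hypergeometric equation, as predicted by Lukyanov and Zamolodchikov. Every Bazhanov--Lukyanov oper with $L$ apparent singularities gives a joint eigenvector at level $L$, whose eigenvalues are its periods. We do not prove that these eigenvectors form a basis.
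\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and overview}

Let $\phi=(\phi_1,\phi_2,\phi_3)$ be a triple of chiral bosons, with currents $J_i=\del\phi_i$ normalised by $J_i(t)J_j(0)\sim\delta_{ij}/t^2$. Choose complex numbers $\theta_i$ with $\theta_1^2+\theta_2^2+\theta_3^2=1$, and put $a_i=2\theta_i^2$. The conformal limit of the \emph{Fateev model} \cite{Fa} is defined by the fermionic screening charges $Q_i=\oint e^{\e_i\cdot\phi}$, where
\[
\e_0=(\theta_1,\theta_2,\theta_3),\quad \e_1=(\theta_1,-\theta_2,-\theta_3),\quad
\e_2=(-\theta_1,\theta_2,-\theta_3),\quad \e_3=(-\theta_1,-\theta_2,\theta_3).
\]
Its \emph{local integrals of motion} $I_1,I_3,I_5,\dots$ are zero modes, on the cylinder, of differential polynomials in the $J_i$. They commute with the $Q_i$ and with each other. They act on the Fock module $\F_P$ in which the zero mode of $J_i$ is $P_i$, and they preserve its finite-dimensional subspace $\F_P[L]$ of level $L$. The problem is to find their joint eigenvalues.

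For quantum KdV theory, the ODE/IM correspondence \cite{DT,BLZ3} proposes an answer in terms of a Schr\"odinger equation. For the Fateev model the relevant equation is
\begin{equation}\label{ode}
\chi''=\big(U(z)+\lambda^2\P(z)\big)\chi,\qquad \P(z)=z^{a_1-2}(1-z)^{a_2-2}.
\end{equation}
We call a rational function $U$ an \emph{oper of level $L$} if the following conditions hold. At $\lambda=0$, the points $0,1,\infty$ are regular singularities with exponent differences $p_1,p_2,p_3$, where $p_i=2\theta_iP_i$. There are exactly $L$ further poles $x_a$, with leading terms $2/(z-x_a)^2$. Finally, \eqref{ode} has no monodromy around any $x_a$, for any $\lambda$. There is a unique oper of level $0$, and it is hypergeometric.

Integrating the WKB expansion of \eqref{ode} over a Pochhammer contour gives numbers $q_1(U),q_3(U),\dots$, which we normalise in \S\ref{sec:periods}. Two predictions have been made about them.
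\begin{enumerate}
\item The periods of the oper of level $0$ are the vacuum eigenvalues of the $I_s$. This is due to Lukyanov and Zamolodchikov \cite{LZ}; see also \cite{Lu}.
\item The periods of any oper of level $L$ are joint eigenvalues of the $I_s$ on $\F_P[L]$. This is due to Bazhanov and Lukyanov \cite{BL}.
\end{enumerate}
Three of the four screenings define the coset algebra $\widehat\sl_2\oplus\widehat\sl_2/\widehat\sl_2$ \cite{FSe,FJM}. The predictions are therefore related to conjectures on affine Gaudin models \cite{FF,LVY,KL}. To our knowledge the published comparisons of full eigenvalues are confined to low spins, and this includes the recent work \cite{LM,Coset} on closely related models. We prove both predictions. Here \emph{generic} means outside a countable union of proper algebraic subvarieties.

\begin{theorem}\label{main}
Let $\theta$ be generic.
\begin{enumerate}[(i)]
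\item There are mutually commuting densities $h_s=J_1^{s+1}+\cdots$, of weight $s+1$ for $s=1,3,5,\dots$, which are conserved by $Q_0,\dots,Q_3$. Up to total derivatives, $h_s$ is the only density with this weight and leading term which commutes with $h_3$. Let $I_s$ be its zero mode.
\item For every $P$, the eigenvalue of $I_s$ on the highest weight vector of $\F_P$ is the period $q_s$ of the oper of level $0$.
\item Let $(\theta,P)$ be generic. For every $L$ and every oper $U$ of level $L$, there is a nonzero $\Psi\in\F_P[L]$ such that $I_s\Psi=q_s(U)\Psi$ for all odd $s$.
\end{enumerate}
\end{theorem}

Part (i) serves to specify the operators; the main results are (ii) and (iii). It is further conjectured in \cite{BL} that the opers of level $L$ label a basis of $\F_P[L]$. That completeness statement is not proved here.

\bigskip

Let us describe the argument. Fix $s$. When $a_1=2m/s$ for a positive integer $m$, the $s^{\rm th}$ WKB form is single-valued near $z=0$, and its period becomes a residue. At the same couplings, a product of $2m$ dual screening currents can be integrated over a compact twisted cycle, and the result is a \emph{local} density of weight $s+1$. This is a version of the resonance between local and non-local charges which is familiar from quantum KdV theory \cite{BLZ2}.

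This density makes sense in an $\widehat\sl_2$ Gaudin model with any number of sites. With so many parameters available, its eigenvalues are determined by affine Weyl group invariance, up to a factor and an additive constant. The resonant couplings are Zariski dense, so the resulting formula extends to generic $\theta$. The additive constant is then removed by interpolation in the spin.

\bigskip

The plan of the paper is as follows.

In \S\ref{sec:model} we fix conventions for densities and define the periods.

In \S\ref{sec:gaudin} we construct the resonant density of the Gaudin model, and in \S\ref{sec:eig} we compute its eigenvalues. The main result there is Theorem \ref{residue}.

In \S\ref{sec:vectors} we associate Fock vectors with opers, for momenta lying on certain hyperplanes.

In \S\ref{sec:generic} we pass to generic parameters and prove Theorem \ref{main}. Some remaining questions are noted in \S\ref{sec:disc}.

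Appendix \ref{app} shows that a certain Coulomb gas integral does not vanish.

\section{Densities and periods}\label{sec:model}

\subsection{Densities}
Let $\mathcal V$ be a vertex algebra with translation operator $\del$. Its elements will be called \emph{densities}. The quotient $\mathcal V/\del\mathcal V$ is a Lie algebra with bracket $A_{(0)}B$, and two densities \emph{commute} if their classes do. A density $A$ is \emph{conserved} by a screening current $S$, or by its charge, if $S_{(0)}A$ is a total derivative. By skew-symmetry, it is equivalent to ask that $A_{(0)}S$ be a total derivative.

Our vertex algebras are generated by currents and free fields. On a highest weight module we expand the generators as $X(t)=\sum_nX_ne^{-nt}$ and define composite fields by point splitting in $t$. The constant Fourier coefficient of $A(t)$ is denoted $o(A)$. The map $o$ is a representation of $\mathcal V/\del\mathcal V$.

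Let $\H$ be the vertex algebra generated by $J_1,J_2,J_3$. We shall use the dual screening currents, cf.\ \cite{FSe},
\begin{equation}\label{dual}
S^+=-(\e_0\cdot J)\,e^{-\phi_1/\theta_1},\qquad S^-=(\e_2\cdot J)\,e^{\phi_1/\theta_1}.
\end{equation}
Products of free fields are always normally ordered. Let $G$ be the group of order four which changes the signs of an even number of the $\phi_i$. It permutes the $Q_i$.

\begin{lemma}\label{QS}
The group $G$ permutes $S^+,S^-$ up to signs and total derivatives. Each $Q_iS^\pm$ is a total derivative.
\end{lemma}
\begin{proof}
Changing the signs of $\phi_1,\phi_3$ exchanges $S^+$ and $-S^-$. Changing those of $\phi_2,\phi_3$ sends $S^+$ to $-S^+$ plus a total derivative, because $(\e_0+\e_1)\cdot J=2\theta_1J_1$. It therefore suffices to consider $Q_2S^+$ and $Q_0S^+$. In the first case the operator product is regular. In the second it equals $\big(t^{-2}-t^{-1}\e_0\cdot J(0)\big)e^{\e_0\cdot\phi(t)-\phi_1(0)/\theta_1}$, which has no residue.
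\end{proof}

\subsection{Periods}\label{sec:periods}
Throughout the paper $s=2n-1$. In the coordinate $\xi$ with $d\xi=\P^{1/2}dz$, the function $\hat\chi=\P^{1/4}\chi$ obeys an equation $\hat\chi_{\xi\xi}=(V+\lambda^2)\hat\chi$. Up to numerical factors and exact terms, its WKB forms are $R_n(V)d\xi$. Here the Gelfand--Dickey polynomials $R_n=V^n+\cdots$ are homogeneous of weight $2n$, where $V$ has weight $2$ and $\del_\xi$ has weight $1$. They are defined by
\[
R_0=1,\qquad \del_\xi R_{n+1}=\tfrac{2n+2}{2n+1}\big(V\del_\xi+\tfrac12V_\xi-\tfrac14\del_\xi^3\big)R_n .
\]
We need two standard properties \cite{Di}. The first is $\del R_n/\del V=nR_{n-1}$. The second is
\begin{equation}\label{darboux}
R_n(u^2+u_\xi)-R_n(u^2-u_\xi)\in\del_\xi\,\CC[u,u_\xi,\dots].
\end{equation}

Centre $\xi$ at a pole $x_a$ and write $V=2\xi^{-2}+V_{-1}\xi^{-1}+V_0+V_1\xi+\cdots$. The condition for trivial monodromy is $\frac14V_{-1}^3-V_{-1}(V_0+\lambda^2)+V_1=0$, so $V_{-1}=V_1=0$. Thus a solution at $\lambda=0$ with a pole is a multiple of $\xi^{-1}+O(\xi)$. Its logarithmic derivative $u$ has $u^2+u_\xi=V$, while $u^2-u_\xi$ is regular. By \eqref{darboux}, $R_n(V)d\xi$ has no residue at $x_a$.

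The form $R_n(V)d\xi$ is $\P^{-s/2}$ times a rational form. It therefore defines a class in the twisted de Rham cohomology of $\CC\setminus\{0,1\}$. This is the $\widehat\sl_2$ case of the classes attached to affine opers in \cite{LVY}. For generic $\theta$ the cohomology is one-dimensional, and we define $q_s(U)$ by
\begin{equation}\label{qdef}
R_n(V)d\xi=q_s(U)\,\Omega_s+d\big(\P^{-s/2}\cdot\text{rational}\big),\qquad
\Omega_s=\frac{\theta_1^{2n}\,\P^{-s/2}dz}{z^{2n}(1-z)^n}.
\end{equation}
So $q_s(U)$ is the ratio of the Pochhammer integrals of $R_n(V)d\xi$ and $\Omega_s$. It is a rational function of $\theta$ and of the oper. After removing the poles at the $x_a$, one computes it from
\begin{equation}\label{beta}
z^i(1-z)^j\omega\equiv\frac{(A)_i(B)_j}{(A+B)_{i+j}}\,\omega,\qquad \omega=z^{A-1}(1-z)^{B-1}dz,\quad i,j\in\ZZ .
\end{equation}
At level $0$, the part of $U$ which depends on $P$ is
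\begin{equation}\label{U0}
\frac{p_1^2(1-z)+p_2^2z-p_3^2z(1-z)}{4z^2(1-z)^2}.
\end{equation}
The corresponding period $q_s^{\rm vac}=P_1^{s+1}+\cdots$ is a polynomial in the $P_i^2$.

\section{The Gaudin model at resonant level}\label{sec:gaudin}

\subsection{Bethe vectors}
Consider $\widehat\sl_2$, including its derivation. It has simple roots $\alpha_0,\alpha_1$ of square length $2$, Weyl vector $\rho$, lowering generators $\f_0,\f_1$ and currents $e,h,f$. Place Verma modules $M_{\lambda_j}$, with highest weight vectors $v_j$ and levels $k_j$, at distinct points $z_1=0,z_2,\dots,z_N$. The quadratic Hamiltonians are $H_j=\sum_{i\ne j}\Xi_{ij}/(z_j-z_i)$, where $\Xi$ is the canonical element of the invariant form.

Given further distinct points $w_1,\dots,w_r$ with colours $c(a)\in\{0,1\}$, put
\begin{gather*}
\psi(w)=\sum\bigotimes_{j=1}^N\frac{\f_{c(a_1)}\cdots\f_{c(a_l)}v_j}{(w_{a_1}-w_{a_2})\cdots(w_{a_l}-z_j)},\\
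T_i^w(z)=z^{(\lambda_1,\alpha_i)}\prod_{j\ge2}(1-z/z_j)^{(\lambda_j,\alpha_i)}\prod_a(1-z/w_a)^{-(\alpha_{c(a)},\alpha_i)},\qquad i=0,1 .
\end{gather*}
The sum runs over all distributions of $1,\dots,r$ into $N$ ordered lists $(a_1,\dots,a_l)$, one for each site. The Bethe equations are
\begin{equation}\label{bethe}
\sum_j\frac{(\lambda_j,\alpha_{c(a)})}{w_a-z_j}=\sum_{b\neq a}\frac{(\alpha_{c(b)},\alpha_{c(a)})}{w_a-w_b}.
\end{equation}
They say that $T^w_{c(a)}$ has no residue at $w_a$. By \cite{SV,RV}, if they hold then $\psi(w)$ is singular for the diagonal action, and
\begin{equation}\label{SV}
H_j\psi(w)=\Big(\sum_{i\ne j}\frac{(\lambda_j,\lambda_i)}{z_j-z_i}-\sum_a\frac{(\lambda_j,\alpha_{c(a)})}{z_j-w_a}\Big)\psi(w).
\end{equation}

Let $M_0$ be the Verma module of weight zero, with highest weight vector $v_0$. Let $M_0'$ be the kernel of its projection onto the trivial module. Appending copies of $M_0$ at points $\zeta_1,\dots,\zeta_r$ does not change \eqref{bethe}. The new Bethe vector $\psi(w;\zeta)$ projects onto $\psi(w)$, and
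\begin{equation}\label{pole}
\lim_{\zeta\to w}\ \prod_a(w_a-\zeta_a)\,\psi(w;\zeta)=v\otimes\f_{c(1)}v_0\otimes\dots\otimes\f_{c(r)}v_0,\qquad v=\bigotimes_jv_j .
\end{equation}
In particular $\psi(w;\zeta)\neq0$ for generic $\zeta$.

\subsection{Screening currents}
Put $\kappa=k_1+2\ne0$. The Wakimoto realisation \cite{Fr} embeds the affine vertex algebra $V^{k_1}$ in the free field algebra $W$ with $\beta(t)\gamma(0)\sim1/t$ and $b(t)b(0)\sim2\kappa/t^2$:
\begin{equation}\label{wak}
e^{(1)}=\beta,\qquad h^{(1)}=-2\gamma\beta+b,\qquad f^{(1)}=-\gamma^2\beta+k_1\del\gamma+\gamma b .
\end{equation}
On the cylinder, $o(\gamma\beta)$ has the value $\frac12$ on a highest weight vector. So in the Wakimoto module of highest weight $\lambda_1$, the zero mode of $b$ is $(\lambda_1+\rho,\alpha_1)$.

Let $V_\pm$ be the vertex operators with $\del V_\pm=\pm\kappa^{-1}bV_\pm$. Define
\begin{equation}\label{screen}
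\sS^+=\beta V_-,\qquad \sS^-=\sum_{j\ge2}\frac{D_j}{z_j},\qquad
D_j=\big(f^{(j)}-\gamma h^{(j)}-\gamma^2e^{(j)}-k_j\del\gamma\big)V_+ .
\end{equation}
The fields $\sS^+$ and $\sS^-$ have conformal weights $1$ and $1+2/\kappa$. The first is the usual screening current. It has regular products with $e^{(1)}$ and $h^{(1)}$, and
\begin{equation}\label{fS}
f^{(1)}(t)\,\sS^+(t')\sim\kappa\,\del_{t'}\big(V_-(t')/(t-t')\big).
\end{equation}

\begin{lemma}\label{HS}
The field $D_j$ commutes with the currents $X^{(1)}+X^{(j)}$, for $X=e,h,f$. For generic $k_2,\dots,k_N$, each $H_j$ is, up to a constant, the zero mode of a density conserved by $\sS^\pm$.
\end{lemma}
\begin{proof}
Omit the index $j$ and the factor $V_+$. For $X=e,h,f$, the singular parts of $X^{(1)}(t)D_j(0)$ are
\[
-\frac k{t^2}-\frac{h+2\gamma e}t,\qquad \frac{2k\gamma}{t^2}+\frac{2f+2\gamma^2e}t,\qquad \frac{k\gamma^2}{t^2}+\frac{2\gamma f-\gamma^2h}t .
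\]
Those of $X^{(j)}(t)D_j(0)$ are their negatives.

Let $L^{(i)}$ be the Sugawara vector of site $i$, and $L^{(ij)}$ that of the diagonal currents of sites $i,j$. Up to a constant, $\Xi_{ij}$ is the zero mode of
\[
e^{(i)}f^{(j)}+f^{(i)}e^{(j)}+\tfrac12h^{(i)}h^{(j)}-k_iL^{(j)}-k_jL^{(i)}=(k_i+k_j+2)\big(L^{(ij)}-L^{(i)}-L^{(j)}\big).
\]
Let $\delta_{ij}$ denote the $0$-th product with this density, and let $i,j\geq2$ be distinct. By the first statement,
\[
\delta_{1j}D_j=-(\kappa+k_j)\del D_j,\qquad (\delta_{1j}+\delta_{ij})D_i=-k_j\del D_i .
\]
Also $\delta_{ij}(D_i+D_j)=0$, since $D_i+D_j$ involves sites $i,j$ only through their diagonal currents. Hence $\delta_{1j}/z_j+\sum_i\delta_{ij}/(z_j-z_i)$ sends $\sS^-$ to
\[
\frac{\delta_{1j}D_j}{z_j^2}+\sum_{i\ne1,j}\frac{(\delta_{1j}+\delta_{ij})D_i}{z_iz_j},
\]
which is a total derivative. Next, $\delta_{ij}\sS^+=0$, and \eqref{fS} gives $\delta_{1j}\sS^+=\del(\kappa e^{(j)}V_--k_j\sS^+)$. This deals with $H_j$ for $j\ge2$, and $H_1=-\sum_{j\ge2}H_j$.
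\end{proof}

\subsection{The resonant density}
Fix an odd $s\ge1$ and a prime $m>s+2$, and suppose that
\begin{equation}\label{res}
\kappa=2m/s .
\end{equation}
Put $\epsilon_a=(-1)^{a-1}$ for $1\le a\le 2m$, and $t_{2m}=0$. Each graded component of the product $\sS^{\epsilon_1}(t_1)\cdots\sS^{\epsilon_{2m}}(t_{2m})|0\rangle$ is $\prod_{a<b}(t_a-t_b)^{2\epsilon_a\epsilon_b/\kappa}$ times a rational function with poles only on the diagonals. The weights of the fields add up to $2m+s$, so the component of weight $s+1$ is homogeneous of degree $1-2m$. We define
\begin{equation}\label{Zdef}
\Z=\int_\Gamma\big[\sS^{\epsilon_1}(t_1)\cdots\sS^{\epsilon_{2m}}(t_{2m})|0\rangle\big]_{s+1}\,dt_1\cdots dt_{2m-1},\qquad Z=o(\Z).
\end{equation}

The cycle $\Gamma$ is obtained as follows. The integrand is invariant under rescaling of the $t_a$. Consider the real chamber $t_1>\dots>t_{2m}$ modulo rescaling. After the usual blow-up of the diagonals, its faces correspond to proper clusters of consecutive points. Such a cluster has $2j$ or $2j+1$ points, with $1\le j<m$. The exponent along its face is $-js/m$ modulo integers, so it is not an integer. The chamber therefore has a regularisation \cite{AK}. This is a compact twisted cycle, and integration over it agrees with analytic continuation in the exponents. We take $\Gamma$ to be its product with a circle of rescalings.

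\begin{lemma}\label{stokes}
Let $A$ be a field whose products with $\sS^\pm$ are single-valued. If both $A_{(0)}\sS^\pm$ are total derivatives, then so is $A_{(0)}\Z$.
\end{lemma}
\begin{proof}
Deform the contour of $A$ onto the points $t_a$. The terms with $a<2m$ are exact forms and integrate to zero. In the last term, the derivative in $t_{2m}$ acts on the product as $\del-\sum_{a<2m}\del_{t_a}$.
\end{proof}

The field $\sS^-$ involves the sites $j\ge2$ only through the case $l=1$ of
\[
X^{[l]}=\sum_{j\ge2}z_j^{-l}X^{(j)},\qquad K^{[l]}=\sum_{j\ge2}z_j^{-l}k_j,\qquad l\geq1 .
\]
These have the operator products of $\widehat\sl_2$, with the superscripts adding. Let $\U$ be the universal vertex algebra with these generators and products, graded by the sum of the superscripts. Then $\Z$ is a well-defined element of $W\otimes\U$ of degree $m$, independent of $N$.

\begin{proposition}\label{ZH}
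We have $\Z\in V^{k_1}\otimes\U$, and this remains true if $\Gamma$ is replaced by any compact twisted cycle. The operator $Z$ commutes with every $H_j$ on $\bigotimes_jM_{\lambda_j}$.
\end{proposition}
\begin{proof}
The zero modes of the total currents annihilate $\sS^-$ and send $\sS^+$ to a total derivative. Every $\sS^+$ in \eqref{Zdef} sits at an integration variable, so $\Z$ is $\sl_2$-invariant. Since $\sl_2$ acts locally finitely on $\U$, we get $\Z\in W^{\rm fin}\otimes\U$, where $W^{\rm fin}\supset V^{k_1}$ is the submodule of $\sl_2$-finite vectors.

Suppose that $W^{\rm fin}/V^{k_1}$ is nonzero in some weight $d\le s+1$, and take $d$ minimal. Then $d>0$, since the only finite vectors in $\CC[\gamma]$ are the constants. This component of the quotient is killed by the positive modes. If it contains spin $j$, the Sugawara formula gives $d=j(j+1)/\kappa$, that is $sj(j+1)=2md$. Also $j\le d$, since the $h$-weights in this component of $W$ are at most $2d$. So $m$ divides $j$ or $j+1$, with $1\le j\le s+1$. This contradicts $m>s+2$.

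By Lemmas \ref{HS} and \ref{stokes}, $Z$ commutes with $H_j$ when site $1$ carries a Wakimoto module and the other levels are generic. For generic $\lambda_1$ of level $k_1$ that module is $M_{\lambda_1}$. The identity is polynomial in the weights, so it holds for all of them.
\end{proof}

\section{Eigenvalues of the resonant Hamiltonian}\label{sec:eig}

We keep the assumption \eqref{res}. Consider pairs of formal series $T=(T_0,T_1)$, written as
\[
T_1=z^{p-1}\exp\Big(-\sum_{l\ge1}\tau_l\frac{z^l}l\Big),\qquad T_0T_1=z^{\kappa-2}\exp\Big(-\sum_{l\ge1}\varphi_l\frac{z^l}l\Big).
\]
We always rescale such series to have leading coefficient $1$. For the pair $T^\emptyset$ with no Bethe roots we have $p=(\lambda_1+\rho,\alpha_1)$, and $\tau_l,\varphi_l$ are the values of $o(h^{[l]}),K^{[l]}$ on $v$. Hence $Zv=E(T^\emptyset)v$ for a universal polynomial $E$ in $p,\tau_l,\varphi_l$. It is homogeneous of degree $m$, where $\tau_l,\varphi_l$ have degree $l$ and $p$ has degree $0$.

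\subsection{Bethe roots as additional sites}
The next statement is the analogue for $Z$ of the eigenvalue formula of \cite{FFR}.

\begin{proposition}\label{eig}
If the Bethe equations hold, then $Z\psi(w)=E(T^w)\psi(w)$.
\end{proposition}
\begin{proof}
By appending sites of weight zero we may assume $N>2r$. Let $\mathcal B$ be the variety of all positions, weights and roots satisfying \eqref{bethe}, with $k_1$ and the colours fixed. The equations are independent affine-linear conditions on the weights, since a Cauchy matrix has full rank. So $\mathcal B$ is irreducible. By \eqref{pole}, $\psi(w)$ is generically nonzero on $\mathcal B$.

We first show that $Z\psi(w)$ is proportional to $\psi(w)$. Take a generic configuration in which $r$ of the sites, at $\zeta_1,\dots,\zeta_r$, have weight zero. The vector on the right of \eqref{pole} is an eigenvector of their Hamiltonians $H_{\zeta_a}$, with nonzero eigenvalues
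\[
\mathcal E_a=-\sum_j\frac{(\lambda_j,\alpha_{c(a)})}{\zeta_a-z_j}+\sum_{b\ne a}\frac{(\alpha_{c(b)},\alpha_{c(a)})}{\zeta_a-\zeta_b},
\]
where $j$ runs over the other sites. This joint eigenvalue has algebraic multiplicity one in its weight space. To see this, filter each $M_0$ by $M_0'$. On a subquotient whose $a^{\rm th}$ factor is trivial, $H_{\zeta_a}$ vanishes. If all $r$ factors are $M_0'$, the weight space is spanned by vectors of the same form with the colours permuted, and these have different eigenvalues.

Now give these $r$ sites small generic weights. By the implicit function theorem, \eqref{bethe} has a solution with $w_a\to\zeta_a$ as the weights tend to zero. By \eqref{bethe}, its eigenvalues \eqref{SV} tend to $\mathcal E_a$. Hence on an open subset of $\mathcal B$, the vector $\psi(w)$ lies in a one-dimensional joint eigenspace. This eigenspace is preserved by $Z$. So $Z\psi(w)\wedge\psi(w)=0$ on all of $\mathcal B$.

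Finally, take a point of $\mathcal B$ with $\psi(w)\ne0$, and append $r$ more sites of weight zero. Then $\psi(w;\zeta)$ is an eigenvector of $Z$, with the same eigenvalue as its projection $\psi(w)$. The limit \eqref{pole} is the highest weight vector of a model with weights $-\alpha_{c(a)}$ at the points $w_a$. So the eigenvalue is $E(T^w)$. The identity extends to $\mathcal B$ by continuity.
\end{proof}

\subsection{Weyl group invariance}
For $i=0,1$, let $Y=\int_0^zT_i\,dz$, integrated term by term. Let $\sigma_i$ send $(T_i,T_{1-i})$ to $(T_iY^{-2},T_{1-i}Y^2)$. This is the reproduction procedure of \cite{MV}. It acts rationally on the coordinates $p,\tau_l$, and it fixes the $\varphi_l$.

\begin{proposition}\label{weyl}
The polynomial $E$ is invariant under $\sigma_0$ and $\sigma_1$.
\end{proposition}
\begin{proof}
Suppose that $(\lambda_1+\rho,\alpha_i)=d$ is a positive integer, that $(\lambda_j,\alpha_i)=1$ for $j\geq2$, and that the $z_j$ are generic. For $N>m$, the resulting values of $p$ and of $\tau_l,\varphi_l$ with $l\le m$ are Zariski dense. It is therefore enough to treat $T=T^\emptyset$ of this kind. Then $Y$ is a polynomial.

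For generic $C\in\CC$, give the colour $i$ to the zeros $w$ of $Y+C$. They solve \eqref{bethe}, because $T_i/(Y+C)^2$ is a derivative. The Bethe vector is
\[
\psi(w)=\prod_a\Big(\sum_j\frac{\f_i^{(j)}}{w_a-z_j}\Big)v\neq0 .
\]
So $E(T^w)$ is an eigenvalue of $Z$ on a fixed finite-dimensional space, and it does not depend on $C$. Letting $C\to\infty$ shows that it equals $E(T)$.

As $C\to0$, exactly $d$ roots tend to $0$. The others tend to the zeros of $Y/z^d$, which are simple and distinct from the sites. After rescaling, $\psi(w)$ tends to the Bethe vector with these remaining roots, built on the singular vector $\f_i^dv_1$ in place of $v_1$. By Proposition \ref{eig}, the eigenvalue of $Z$ on this vector is $E(\sigma_iT)$.
\end{proof}

\subsection{The residue formula}
Given $T$, put $d\xi=(T_0T_1)^{1/2}dz$ and $\hat\chi=(T_0/T_1)^{1/4}$, and define
\[
V=\hat\chi_{\xi\xi}/\hat\chi,\qquad R(T)=\Res_{z=0}R_n(V)\,d\xi .
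\]
By \eqref{res}, this form is $z^{-m-1}dz$ times a power series. So $R$ is a polynomial in $p,\tau_l,\varphi_l$, homogeneous of degree $m$. It depends on $p$: its coefficient of $p^{s+1}$ is $2^{-s-1}$ times the coefficient of $z^m$ in $\exp(\frac s2\sum_l\varphi_lz^l/l)$.

The map $\sigma_1$ replaces $\hat\chi$ by the second solution $\hat\chi\int\hat\chi^{-2}d\xi$, so it preserves $V$. By \eqref{darboux}, $R$ is symmetric in $T_0$ and $T_1$. Thus $R$ is invariant under both $\sigma_i$.

\begin{theorem}\label{residue}
We have $E=cR+g$, where $c$ is a nonzero constant and $g$ is a polynomial in the $\varphi_l$ alone.
\end{theorem}
\begin{proof}
Apply $\sigma_1$ and then $\sigma_0$. Expanding $Y$, one finds that $p\mapsto p+2\kappa$ and
\[
\tau_l\mapsto\mu_l(p)\,\tau_l+(\text{terms free of }\tau_l,\tau_{l+1},\dots),\qquad
\mu_l(p)=\frac{(l-p)(l-\kappa-p)}{(l+p)(l+\kappa+p)} .
\]
Let $F\neq0$ be any invariant polynomial which is homogeneous of degree $m$. Order the monomials in the $\tau_l$ lexicographically, with $\tau_m>\dots>\tau_1$. If the leading term of $F$ is $C(p,\varphi)\prod_l\tau_l^{d_l}$, then
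\begin{equation}\label{diff}
C(p+2\kappa,\varphi)\prod_l\mu_l(p)^{d_l}=C(p,\varphi).
\end{equation}
If all $d_l$ vanish, it follows that $F$ depends only on the $\varphi_l$.

Otherwise, \eqref{diff} shows that $\prod_l\mu_l^{d_l}$ has equally many zeros and poles in each coset of $\kappa\ZZ$. So whenever $d_l>0$, there is an $l'$ with $d_{l'}>0$ and $l+l'\in\kappa\ZZ$. Since $s$ is prime to $2m$ and $l,l'\le m$, this forces $l=m$. By homogeneity the leading term is then $C(p)\tau_m$, and \eqref{diff} determines $C$ up to a scalar. This case applies to $R$. Subtracting a suitable multiple of $R$ from $E$ therefore leaves a polynomial in the $\varphi_l$.

To prove $c\ne0$, we show that $E$ depends on $p$. Take $N=2$ and $z_2=k_2=1$. The coefficient of $p^{s+1}$ in $E$ is that of $b^{s+1}$ in $\Z$. To compute it we need the vacuum coefficient of the product of the fields \eqref{screen} with the factors $V_\pm$ removed. The current $\beta+e^{(2)}$ commutes with these fields and with $e^{(2)}$. So each $\beta$ in turn may be replaced by $-e^{(2)}$, after which $\gamma$ may be set to zero. What remains is a level one correlator of $e$'s and $f$'s, namely $\pm\prod_{a<b}(t_a-t_b)^{2\epsilon_a\epsilon_b}$. Hence the coefficient is a nonzero multiple of
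\begin{equation}\label{coulomb}
\int_\Gamma\prod_{a<b}(t_a-t_b)^{(2+s/m)\epsilon_a\epsilon_b}\Big(\sum_a\epsilon_at_a\Big)^{s+1}dt_1\cdots dt_{2m-1}.
\end{equation}
This integral is nonzero by Proposition \ref{nonzero}.
\end{proof}

\section{From opers to Fock vectors}\label{sec:vectors}

In this section $U$ is an oper of level $L$ whose momenta lie on a hyperplane
\[
\Pi_\ell:\quad p_1+p_2+p_3=2\ell+1,\qquad \ell\in\ZZ,\quad \ell\ge3L .
\]
We also assume that
\begin{equation}\label{gen}
a_1a_2a_3\ne0,\qquad p_1,\ p_2,\ p_1+p_2\notin\QQ+\QQ a_1+\QQ a_2 .
\end{equation}
Take two sites $z_1=0$ and $z_2=1$, with levels $k_j=a_j-2$ and $(\lambda_j+\rho,\alpha_1)=p_j$. Put $M=M_{\lambda_1}\otimes M_{\lambda_2}$. We assume \eqref{res} only in statements about $Z$.

\subsection{A singular vector}

\begin{lemma}\label{quasi}
At $\lambda=0$, equation \eqref{ode} has a solution
\[
\chi=z^{(1-p_1)/2}(1-z)^{(1-p_2)/2}\,y_1/y_0,\qquad y_0=\prod_a(1-z/x_a),
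\]
where $y_1$ is a polynomial of degree $L+\ell$ with $y_1(0)=1$ and $y_1(1)\neq0$.
\end{lemma}
\begin{proof}
The monodromy is a rank two representation of the fundamental group of $\CC\setminus\{0,1\}$. On $\Pi_\ell$, a product of eigenvalues at $0,1,\infty$ equals $1$, so the representation is reducible. By \eqref{gen}, an invariant line has one of two types. Either it has exponents $(1-p_1)/2$ and $(1-p_2)/2$ and grows as $z^{(1+p_3)/2}$, or the signs of all three $p_i$ are reversed. In the second case the polynomial numerator would have degree $L-\ell-1<0$.
\end{proof}

Put $T^U=(\P\chi^2,\chi^{-2})$. The potential $V$ attached to $T^U$ in \S\ref{sec:eig} is the one attached to $U$ in \S\ref{sec:periods}.

\begin{lemma}\label{sing}
There is a nonzero singular vector $\psi\in M$, of weight $\lambda_1+\lambda_2-L\alpha_0-(L+\ell)\alpha_1$, such that $Z\psi=E(T^U)\psi$ whenever \eqref{res} holds. It does not lie in $\f_0M+\f_1M$.
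\end{lemma}
\begin{proof}
If $y_0$ and $y_1$ are coprime, their zeros solve the Bethe equations, with colours $0$ and $1$ respectively. Indeed, $\chi^{-2}$ has no residue at a zero of $\chi$, since $\chi''$ vanishes there. By \S\ref{sec:periods}, $\P\chi^2dz=\hat\chi^2d\xi$ has no residue at $x_a$. In general, however, $y_1$ may have triple zeros at some of the $x_a$, and we first perturb these away.

Choose a polynomial $\tilde y$ of degree less than $4L\le\deg y_1$ such that, at each of these $x_a$, the function $\tilde\chi=\chi\tilde y/y_1$ agrees up to $O((z-x_a)^3)$ with a local solution having a pole. Then $\varrho=\tilde\chi''-U\tilde\chi$ vanishes at these points. Put $\chi_\varepsilon=\chi+\varepsilon\tilde\chi$.

Append $r=2L+\ell$ sites at generic points. They multiply $T_i$ by factors $G_i$. The zeros of $y_0$ and $y_1+\varepsilon\tilde y$ solve the new Bethe equations if and only if
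\[
\frac{G_1'}{G_1}(w)=\frac{\chi_\varepsilon''(w)}{\chi_\varepsilon'(w)}=\frac{\varepsilon\varrho(w)}{\chi_\varepsilon'(w)}\quad\text{at each zero $w$ of }\chi_\varepsilon,
\]
and $G_0\P\chi_\varepsilon^2$ has no residue at any $x_a$. The latter conditions prescribe values of $G_0'/G_0$ which are $O(\varepsilon)$. The prescribed values of $G_1'/G_1$ are also $O(\varepsilon)$. For the three zeros $w$ emerging from a triple zero, this holds because $w-x_a$ and $\chi_\varepsilon'(w)$ are both of exact order $\varepsilon^{1/3}$. These three zeros are at mutual distances of order $\varepsilon^{1/3}$, so the divided differences of the values tend to zero too. By Newton interpolation we can satisfy all the conditions with weights at the new sites which are rational in $\varepsilon$ and vanish at $\varepsilon=0$.

Append a further $r$ sites of weight zero, so that by \eqref{pole} the Bethe vector is a nonzero rational function of $\varepsilon$. Its leading coefficient at $\varepsilon=0$ is a nonzero singular vector $\psi'\in M\otimes M_0^{\otimes2r}$. By \eqref{SV}, the Hamiltonians of the $2r$ auxiliary sites annihilate $\psi'$. By Proposition \ref{eig}, $Z\psi'=E(T^U)\psi'$.

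Let $\psi$ be the projection of $\psi'$ to $M$. To see that it is nonzero, note that \eqref{gen} implies
\begin{equation}\label{KK}
(\nu,\nu)-2(\lambda_1+\lambda_2+\rho-\nu',\nu)\ne0
\end{equation}
for all non-negative integer combinations $\nu,\nu'$ of simple roots with $\nu\ne0$. Let $\zeta$ be the last site, and let $\bar M$ be the product of the other factors. On each weight space of $\bar M\otimes M_0'$ we have $\zeta H_\zeta\to\Xi$ as $\zeta\to\infty$. Here $2\Xi$ is the total Casimir minus those of the two factors, and the Casimir of $M_0'$ is zero. Using Verma flags, one sees that the eigenvalues of $2\Xi$ are of the form \eqref{KK}. So for generic $\zeta$, the operator $H_\zeta$ is invertible there, and $\psi'$ has nonzero projection to $\bar M$. Repeating this argument gives $\psi\ne0$.

Finally, by \eqref{KK} the Casimir eigenvalue of $\psi$ does not occur in any higher weight space of $M$. This proves the last assertion.
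\end{proof}

\subsection{Reduction to three bosons}
When $a_1=2m/s$, let $\tilde\Z\in\H$ be defined by \eqref{Zdef} with the currents $S^\pm$ of \eqref{dual} in place of $\sS^\pm$.

\begin{proposition}\label{fock}
There is a nonzero $\Psi\in\F_P[L]$ such that $o(\tilde\Z)\Psi=E(T^U)\Psi$ whenever \eqref{res} holds.
\end{proposition}
\begin{proof}
By \eqref{gen}, both Verma modules are irreducible, so they are Wakimoto modules. Use \eqref{wak} at both sites, with fields $\beta_j,\gamma_j,b_j$. Put $\eta=\gamma_2-\gamma_1$ and $\beta_*=\beta_1+\beta_2$. Then $(\beta_2,\eta)$ and $(\beta_*,\gamma_1)$ are commuting $\beta\gamma$ systems, and
\[
\sS^+=(\beta_*-\beta_2)V_-,\qquad \sS^-=(-\eta^2\beta_2+k_2\del\eta+\eta b_2)V_+ .
\]
Neither field involves $\gamma_1$. Now $\beta_*$ is the total current $e$. Its non-negative modes annihilate $\psi$, so $\psi$ contains no modes of $\gamma_1$. By Lemma \ref{sing}, $\psi$ remains nonzero modulo the images of the negative modes of $\beta_*$. We may therefore set $\beta_*=0$. This leaves an eigenvector $\bar\psi\ne0$ in the Fock module of $\beta_2,\eta,b_1,b_2$.

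Next bosonise as in \cite{FMS}, by setting $\eta=e^{\int C}$ and $\beta_2=Ae^{-\int C}$. Here $A,C$ are currents with $(A,A)=(A,C)=1$ and $(C,C)=0$, where the bracket is the coefficient of the double pole. Wick's theorem gives $\eta\beta_2=A-C$ and $\eta^2\beta_2=(A-2C)e^{\int C}$. Thus
\[
\sS^+=-Ae^{-\int\Theta},\qquad \sS^-=Be^{\int\Theta},\qquad \Theta=C+b_1/a_1,\quad B=-A+a_2C+b_2 .
\]
Using $(b_j,b_j)=2a_j$, we find
\[
(\Theta,\Theta)=2/a_1,\qquad (A,\Theta)=-(B,\Theta)=(A,A)=(B,B)=1,\qquad (A,B)=a_2-1 .
\]
This is the Gram matrix of $J_1/\theta_1$, $\e_0\cdot J$, $\e_2\cdot J$. Identify $\Theta,A,B$ with these currents. Then $\sS^\pm$ become $S^\pm$, and $\Z$ becomes $\tilde\Z$. The remaining current $\bar h=-2(A-C)+b_1+b_2$ is the image of the total current $h$. It is orthogonal to $\Theta,A,B$, and $(\bar h,\bar h)=-2a_3\ne0$.

The irreducible $\beta_2\eta$ Fock module embeds in the sum of the bosonic Fock modules with $o(C)=0$ and $o(A)\in\frac12+\ZZ$. The weight of $\psi$ shows that $\bar\psi$ has level $L$ and $o(A)=\ell+\frac12$. Since $o(b_j)=p_j$, its momentum $P'$ satisfies
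\[
P_1'/\theta_1=p_1/a_1,\qquad \e_0\cdot P'=\ell+\tfrac12,\qquad \e_2\cdot P'=p_2-\ell-\tfrac12 .
\]
On $\Pi_\ell$ this says that $P'=P$. The positive modes of $\bar h$ annihilate $\bar\psi$. So $\bar\psi$ is the tensor product of the highest weight vector for $\bar h$ with the required vector $\Psi$.
\end{proof}

\begin{lemma}\label{cons}
Let $a_1=2m/s$ and $a_2a_3\neq0$. Then $\tilde\Z$ is conserved by the $Q_i$ and by $S^\pm$. It commutes with every density in $\H$ which is conserved by $S^\pm$.
\end{lemma}
\begin{proof}
The proof of Lemma \ref{stokes} applies to $\tilde\Z$. It gives the last assertion and, together with Lemma \ref{QS}, conservation by the $Q_i$.

By \eqref{fS}, the operator $\sS^+_{(0)}$ annihilates $V^{k_1}\otimes\U$. So by Proposition \ref{ZH} and the reduction just described, $\tilde\Z$ is conserved by $S^+$, for any choice of cycle. Now apply the element of $G$ which exchanges $S^+$ and $-S^-$. Modulo total derivatives we may translate the points so that an $S^-$ is again at the origin. The result is $\tilde\Z$ for another cycle, so it is conserved by $S^+$. Hence $\tilde\Z$ is conserved by $S^-$.
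\end{proof}

\section{Generic couplings}\label{sec:generic}

\subsection{Construction of the densities}\label{sec:constr}
For fixed $s$, the equations $a_1=2m/s$ define infinitely many curves on the irreducible quadric $\sum\theta_i^2=1$. We call them \emph{resonant curves}. Consider a finite linear system whose coefficients are rational functions on the quadric. For all but finitely many resonant curves, its solution space at the generic point of the curve is the specialisation of its generic solution space.

Apply Proposition \ref{fock} with $L=0$, together with Theorem \ref{residue}. Take residues in \eqref{qdef}. On almost every resonant curve, the vacuum eigenvalue of $o(\tilde\Z)$ is then
\begin{equation}\label{vac}
c'q_s^{\rm vac}+g,\qquad c'=c\,\Res_{z=0}\Omega_s .
\end{equation}
This holds on every $\Pi_\ell$, and hence for all $P$. Both $c'$ and $g$ depend only on $\theta$, and $c'\neq0$ for generic $a_2$.

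Impose the following linear conditions on a density of weight $s+1$, modulo total derivatives.
\begin{enumerate}[(a)]
\item It is conserved by the $Q_i$ and by $S^\pm$.
\item Its vacuum eigenvalue is a linear combination of $q_s^{\rm vac}$ and $1$.
\end{enumerate}
By Lemma \ref{cons} and \eqref{vac}, there is a solution, rational in $\theta$, in which the coefficient of $q_s^{\rm vac}$ is $1$. For $s=3$ choose one and average it over $G$. Call the result $h_3$.

The terms of a density which contain no derivatives give the top degree part of its vacuum eigenvalue. By \eqref{beta} and \eqref{U0}, for $h_3$ these terms are
\begin{equation}\label{h3}
J_1^4+\mu_2J_1^2J_2^2+\mu_3J_1^2J_3^2+(\text{a quartic in }J_2,J_3),\qquad \mu_i=\frac{6a_i}{3a_i-2}.
\end{equation}
These values agree with the coefficients given in \cite{LZ,BL}.

Now add a third condition.
\begin{enumerate}[(a)]\setcounter{enumi}{2}
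\item It commutes with $h_3$.
\end{enumerate}
By Lemma \ref{cons}, $\tilde\Z$ satisfies this too. So for every odd $s$ we obtain a solution $h_s=J_1^{s+1}+\cdots$ of (a)--(c). Its vacuum eigenvalue is $q_s^{\rm vac}+g_s$, for some rational function $g_s(\theta)$.

\subsection{Uniqueness}
Identify $\H$ with the differential polynomials in the $J_i$, and invert $J_1$. By Wick's theorem, $h_{3(0)}$ is a differential operator in the jet variables. It therefore extends to this larger algebra, and it commutes with $\del$.

If a monomial has $r$ derivatives and has degree $d$ in the jets of $J_2$ and $J_3$, call $r+d$ its \emph{depth}. Suppose it is contracted with a monomial of $h_3$ having the corresponding numbers $r',d'$. Let there be $c\geq1$ contractions, of which $c_1$ involve $J_1$. Counting weights, $r$ increases by $r'+2c-1$, and the depth increases by $r'+d'+2c_1-1$. By $G$-invariance $d'$ is even, so the depth increases by at least one. Let $\mathcal D$ be the part of $h_{3(0)}$ which increases it by exactly one.

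\begin{lemma}\label{inj}
Let $\theta$ be generic. Let $x$ have weight $s+1\ge2$ and be homogeneous of positive depth. If $\mathcal Dx$ is a total derivative, then so is $x$.
\end{lemma}
\begin{proof}
It suffices to show that the component of $x$ with the smallest $r$ is a total derivative. So we may take $x$ homogeneous in $r$, and keep only the part of $\mathcal D$ with $r'=0$ and $c=1$. By \eqref{h3}, this part is the evolutionary derivation $\mathcal D_0$ given by
\[
\mathcal D_0J_1=12J_1^2\,\del J_1,\qquad \mathcal D_0J_i=2\mu_i\,\del(J_1^2J_i),\quad i=2,3 .
\]

Since $\mathcal D_0x$ is a total derivative, the variational derivative $\delta x/\delta J_2$ is annihilated by $\nabla=\mathcal D_0-2\mu_2J_1^2\del$. Put $\omega=4\mu_2/(12-2\mu_2)=a_2/(a_2-1)$, which is irrational. The derivation $\nabla$ commutes with $J_1^{-\omega}\del$ and annihilates $J_1^{-\omega}J_2$. It therefore annihilates each
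\[
u_k=(J_1^{-\omega}\del)^k(J_1^{-\omega}J_2),\qquad k\geq0 .
\]
Write $\delta x/\delta J_2$ as a polynomial in the $u_k$, with coefficients depending on the jets of $J_1$ and $J_3$. Each coefficient is annihilated by $\nabla$. But $\nabla$ raises the order of the jets of $J_3$ and of $J_1$, with the nonzero leading factors $2(\mu_3-\mu_2)J_1^2$ and $(12-2\mu_2)J_1^2$. So the coefficients are constants.

Now $u_k$ has degree $-\omega(k+1)$ in the jets of $J_1$, whereas only integer degrees occur in $\delta x/\delta J_2$. So $\delta x/\delta J_2$ is constant. It has weight $s\ge1$, so it is zero. Likewise $\delta x/\delta J_3=0$. If $d>0$, Euler's identity shows that $x$ is a total derivative.

If $d=0$, then $r>0$, and $\delta x/\delta J_1$ is annihilated by $\mathcal D_0-12u\del$, where $u=J_1^2$. This derivation kills $u$. For $k\ge1$ it sends $\del^ku$ to a positive multiple of $\del u\,\del^ku$, plus terms of lower order. Considering the lexicographically leading monomial, we see that it is injective on expressions with $r>0$ derivatives. So $\delta x/\delta J_1=0$. By exactness of the variational complex in weight at least $2$, $x$ is a total derivative.
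\end{proof}

Applying Lemma \ref{inj} successively in each depth shows that a density of weight $s+1$ which commutes with $h_3$ is determined, up to total derivatives, by its coefficient of $J_1^{s+1}$. Consequently, on almost every resonant curve,
\begin{equation}\label{spec}
\tilde\Z\equiv c'h_s\pmod{\del\H},\qquad g=c'g_s .
\end{equation}

\subsection{The additive constant}

\begin{proposition}\label{const}
For every odd $s$ we have $g_s=0$.
\end{proposition}
\begin{proof}
Fix an odd $s_0$, and put $P_2=P_3=0$. Let $A(s)$ be the coefficient of $P_1^{s-s_0}$ in the vacuum eigenvalue of $o(h_s)$, and let $B(s)$ be the same coefficient in $q_s^{\rm vac}$. Then $A(s)=B(s)$ for $s>s_0$, while $A(s_0)-B(s_0)=g_{s_0}$. It is enough to show that each of $A$ and $B$ agrees with a rational function of $s$, both at $s_0$ and at all large odd $s$.

Consider the densities of weight $s+1$ and of a given depth. They have a basis of monomials $J_1^{s+1-\operatorname{wt}X}X$, where $X$ ranges over a finite set independent of $s$. In these bases the matrices of $\del$ and of the components of $h_{3(0)}$ are polynomial in $s$. As $\del$ is injective in positive weight, the quotients by total derivatives form vector bundles near $s=s_0$. By Lemma \ref{inj}, in positive depth $\mathcal D$ has a left inverse on these quotients which is rational in $s$ and regular at $s_0$. Solve condition (c) recursively in the depth. It follows that any fixed finite number of components of $h_s$ are given by rational functions of $s$, at $s_0$ and at all large odd $s$.

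The vacuum eigenvalue of $J_1^kX$ is computed by Wick's theorem, with propagator $\frac14\sinh^{-2}(t/2)-t^{-2}$. It is $P_1^k$ times a series in $P_1^{-1}$ whose coefficients are polynomial in $k$. This formula extends to negative $k$, and by polynomiality it still vanishes on total derivatives. A monomial of depth $\delta$ contributes only powers of $P_1$ with exponent at most $s+1-\delta$. So only depths up to $s_0+1$ affect $A(s)$. This proves the claim for $A$.

For $B$, the relation $\del R_n/\del V=nR_{n-1}$ gives
\[
R_n=\sum_j\binom njV^{n-j}r_j,
\]
where $r_j$ has weight $2j$ and involves only derivatives of $V$. Each monomial of $r_j$ thus has at most $2j/3$ factors. By \eqref{U0}, the difference $z^2(1-z)\P V-\theta_1^2P_1^2$ is a Laurent polynomial in $z$ and $1-z$ which is independent of $P_1$. So the coefficient of $P_1^{2n-2i}$ in $R_n(V)d\xi$ involves only $j\le3i$. It equals $\Omega_s$ times a fixed finite sum of monomials $z^k(1-z)^l$, with coefficients polynomial in $n$. By \eqref{beta}, its normalised period is rational in $s$. It is regular at $s_0$ because $\theta$ is generic.
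\end{proof}

\subsection{Proof of Theorem \ref{main}}
We have constructed the $h_s$ and proved their uniqueness. Each $h_{s'}$ is conserved by $S^\pm$. By Lemma \ref{cons} and \eqref{spec}, it commutes with $h_s$ on infinitely many curves, and hence identically. This proves (i). Part (ii) is Proposition \ref{const}.

For (iii), consider the variety of triples $(\theta,P,U)$ with $U$ of level $L$. For generic $(\theta,P)$, every oper lies on an irreducible component $\mathcal X$ which dominates the parameter space. Restrict for the moment to a dense open subset of $\mathcal X$ on which the projection is flat. Let $\mathcal Y$ be an irreducible component of the preimage of $\Pi_\ell$, with $\ell\ge3L$. Then $\mathcal Y$ dominates $\Pi_\ell$. The union of all such $\mathcal Y$ is dense in $\mathcal X$.

The construction of $\Psi$ in \S\ref{sec:vectors} is algebraic, and it involves neither $s$ nor $m$. Carry it out at the generic point of $\mathcal Y$. This gives a nonzero rational vector-valued function $\Psi$, and the construction specialises on a dense open subset of $\mathcal Y$.

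Now fix $s$. Condition \eqref{gen} holds at the generic points of the divisors $a_1=2m/s$ in $\mathcal Y$. For almost all primes $m$, we may combine Proposition \ref{fock}, Theorem \ref{residue} and \eqref{qdef} at these points. This gives
\[
o(\tilde\Z)\Psi=\big(c'q_s(U)+g\big)\Psi .
\]
Here $g$ is the same as in \eqref{vac}, since it depends only on the levels. By \eqref{spec} and Proposition \ref{const}, we get $I_s\Psi=q_s(U)\Psi$ on infinitely many divisors, and so on all of $\mathcal Y$. The same vector $\Psi$ serves for every $s$.

For any finite set of spins, the existence of a common eigenvector with eigenvalues $q_s(U)$ is a closed condition, on the locus where the $I_s$ and $q_s$ are regular. It therefore holds at every point of $\mathcal X$ with generic $\theta$. Since $\F_P[L]$ is finite-dimensional, the intersection of the eigenspaces over all $s$ is nonzero. \qed

\section{Discussion}\label{sec:disc}

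\subsection{Completeness}
Theorem \ref{main} gives a map from the opers of level $L$ to the joint spectrum on $\F_P[L]$. The dimension of $\F_P[L]$ is the number of partitions of $L$ into parts of three colours. To obtain the bijection conjectured in \cite{BL}, it would now suffice to show that this is the number of opers and that their periods are pairwise distinct. Both assertions concern equation \eqref{ode} alone.

\subsection{The massive model}
The proposals of \cite{Lu,BL} also cover the massive theory, where \eqref{ode} is replaced by the linear problem of a modified sinh-Gordon equation. Our proof uses the chiral vertex algebra throughout, and it gives no information about that case.

\appendix
\section{A Coulomb gas integral}\label{app}

The proof below combines the Jack polynomial expansion of Fendley, Lesage and Saleur \cite{FLS} with the functional relation of Fendley and Saleur \cite{FSa}, which is a form of the Baxter relation of \cite{BLZ2}. We include derivations of both.

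\begin{proposition}\label{nonzero}
For odd $s\ge1$ and prime $m>s+2$, the integral \eqref{coulomb} is nonzero.
\end{proposition}
\begin{proof}
Fix an integer $\ell\ge0$. For a word $\epsilon\in\{\pm1\}^{2j}$ with sum zero, and for small $\nu>0$, put
\[
\mathcal J_\epsilon=\int_{0<t_1<\dots<t_{2j}<2\pi}\ \prod_{a<b}\Big|2\sin\frac{t_a-t_b}2\Big|^{2\nu\epsilon_a\epsilon_b}e^{i\ell\sum_a\epsilon_at_a}\,dt .
\]
Let $A_j$ be the sum over the two alternating words, and $B_j$ the sum over all words. Set $A_0=2$ and $B_0=1$. We continue these functions meromorphically to $\nu_0=1+s/(2m)$.

As in the construction of $\Gamma$, the only cluster in $A_j$, $j\leq m$, with an integer exponent at $\nu_0$ is the total collision in $A_m$. So $A_j$ is regular at $\nu_0$ for $j<m$, and $A_m$ has at most a simple pole. Expand its integrand at the total collision. The residue is a polynomial in $\ell$ of degree at most $s+1$, and its coefficient of $\ell^{s+1}$ is a multiple of \eqref{coulomb}. The two alternating words contribute equally to it, since $s+1$ is even. We show that this coefficient is nonzero.

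\smallskip\noindent\emph{The functional relation.} Put $q=e^{i\pi\nu}$ and $\Delta=q-q^{-1}$. We claim that
\begin{equation}\label{TQ}
\sum_{j=0}^m\Delta^{2j}A_jB_{m-j}=(q^{2m}+q^{-2m})B_m .
\end{equation}
In the product $A_jB_{m-j}$ insert the factor $\prod(1-re^{i(t_b-t_a)})^{2\nu\epsilon_a\epsilon_b}$, with $r<1$. Here $a$ runs over the points of the first integral and $b$ over those of the second. This changes nothing, as one sees by averaging over rotations of the second group of points. Let $r\to1$ and order all the points.

Put $d_a=\epsilon_1+\dots+\epsilon_a$. The phase of the inserted factor is the product of $q^{\epsilon_a(d_{a-1}+d_a)}$ over the first group. Summing over alternating subwords, the coefficient of $\mathcal J_\epsilon$ on the left of \eqref{TQ} is the trace of $X_{2m}\cdots X_1$. Here, with $d=d_{a-1}$,
\[
X_a=\begin{pmatrix}1&\Delta q^{2d+1}\\0&1\end{pmatrix}\ \text{ if }\epsilon_a=1,\qquad
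X_a=\begin{pmatrix}1&0\\\Delta q^{1-2d}&1\end{pmatrix}\ \text{ if }\epsilon_a=-1 .
\]
The matrix $X_a$ sends the column $(q^{2d_{a-1}},1)$ to $q^{1-\epsilon_a}(q^{2d_a},1)$. So the product has the eigenvalue $q^{2m}$. Its determinant is $1$, and \eqref{TQ} follows.

At $\nu_0$ we have $q^{2m}=-1$ and $\Delta\ne0$. It remains to show that $B_j$ is regular at $\nu_0$ for $j<m$, and that the residue of $B_m$ has a nonzero coefficient of $\ell^{s+1}$.

\smallskip\noindent\emph{The Jack expansion.} Expand the factors joining opposite charges by the Cauchy identity for Jack polynomials. Their orthogonality on the torus and their norms \cite[Ch.~VI, \S10]{Ma} give
\[
B_j=\Big(\frac{2\pi}{\Gamma(\nu)}\Big)^{2j}C_j,\qquad
C_j=\sum_{n_1\ge\dots\ge n_j\ge0}\ \prod_{i=1}^jF\big(n_i+\nu(j-i)\big),
\]
where
\[
F(k)=\frac{\Gamma(k+\nu)\,\Gamma(k+\ell+\nu)}{\Gamma(k+1)\,\Gamma(k+\ell+1)} .
\]
The partial sums $C_j(k)$, taken over $n_1+\nu(j-1)\le k$, satisfy
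\begin{equation}\label{rec}
C_j(k)-C_j(k-1)=F(k)\,C_{j-1}(k-\nu).
\end{equation}
For generic $\nu$, let $Y_j\in k^{j(2\nu-1)}\CC[\ell][[k^{-1}]]$ be the formal solution of \eqref{rec} with $Y_0=1$. The Euler--Maclaurin formula gives, by induction, $C_j(k)\sim\sum_{i=0}^jC_{j-i}Y_i(k)$ as $k\to\infty$. This provides the meromorphic continuation of $C_j$. For $0<j<m$ the number $j(2\nu_0-1)$ is not an integer, so $Y_j$ and $C_j$ are regular at $\nu_0$. The pole of $C_m$ cancels that of $Y_m$, which comes from summing the term of order $k^{-1}$.

Put $Y=\sum_jx^jY_j$. The coefficient of $x^m$ in $\log Y$ has the same pole as $Y_m$. Hence the residue of $C_m$ is a nonzero multiple of the coefficient of $x^mk^{-1}$ in
\[
\varrho=\log Y(k)-\log Y(k-1),
\]
evaluated at $\nu_0$. By \eqref{rec}, we have $1=e^{-\varrho}+xF(k)\,Y(k-\nu)/Y(k)$. Moreover $\log Y(k)-\log Y(k-\nu)$ equals $\nu\varrho$ plus terms involving $k$-derivatives of $\varrho$.

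Give $k$ and $\ell$ degree one, and keep the top degree at each order in $x$. The equation becomes
\[
1=e^{-\varrho}+x\big(k(k+\ell)\big)^{\nu-1}e^{-\nu\varrho}.
\]
By Lagrange inversion, the coefficient of $x^m$ in its solution at $\nu_0$ is
\[
\frac1m\binom{-s/2-1}{m-1}\big(k(k+\ell)\big)^{s/2}.
\]
The coefficient of $\ell^{s+1}k^{-1}$ here is $\frac1m\binom{-s/2-1}{m-1}\binom{s/2}{s+1}$. It is nonzero because $s$ is odd.
\end{proof}

\end{document}
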